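\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand\K{\mathfrak{K}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\bbp{\mathbb{P}}
\newcommand\bbq{\mathbb{Q}}
\newcommand\bbr{\mathbb{R}}
\newcommand\bbz{\mathbb{Z}}
\newcommand\e{\varepsilon}
\newcommand\an{^{\mathrm{an}}}
\newcommand\Xd{X^{\mathrm{div}}}
\newcommand\N{\mathrm{N}}
\newcommand\rf{\mathrm{ref}}
\DeclareMathOperator{\vol}{vol}
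\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}

\title{Non-Archimedean geodesics beyond the ample case,\\ and convexity of the Mabuchi functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $L$ be a line bundle with a nonzero plurisection on a projective variety over any non-Archimedean field. Working with metrics on divisorial points, and with no hypothesis on envelopes, we show that finite-energy metrics on $L$ form a complete metric space in which maximal psh segments are geodesics. When $L$ is ample, we prove that the Mabuchi functional is convex along these geodesics. This holds in every characteristic and residue characteristic for smooth varieties, and for log canonical varieties admitting a log resolution.
\end{abstract}

\tableofcontents

\section*{Introduction.}

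\paragraph{The complex picture.} The finite-energy metrics on a polarized complex manifold form a complete geodesic space \cite{Dar}, and the same is true in big classes \cite{DDL}. Most applications of these geodesics rest on a further property: the Mabuchi functional is convex along them \cite{BB,BDL}. In particular, a geodesic whose endpoints have finite entropy has finite entropy throughout.

\paragraph{The non-Archimedean picture.} Let $X$ be a projective variety over a complete non-Archimedean field $\K$. Reboulet \cite[Theorem A]{Reb} proved that if $L$ is ample and continuity of envelopes holds, then any two finite-energy metrics on $L$ are joined by a maximal psh segment. This segment has finite energy, is a $d_1$-geodesic, and is the only psh segment with these endpoints along which the energy is affine.

Continuity of envelopes has since been proved for geometrically unibranch varieties over discretely or trivially valued fields of equal characteristic zero \cite{Wu}, and over trivially valued algebraically closed fields \cite{FHX}. For ample $L$, completeness is treated in \cite{BJ22,BJ21,Reb25}. Big classes have been studied over trivially valued fields of characteristic zero \cite{DXZ,RW}. We improve Reboulet's theorem in two other directions. We remove ampleness over every field, and we show that the geodesics preserve finite entropy, by proving an analogue of the Berman--Berndtsson theorem.

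\paragraph{Finite-energy metrics.} We regard metrics as real functions on the set $\Xd$ of divisorial points. A \emph{Fubini--Study segment} is a finite maximum of paths
$$[0,1]\ni t\mapsto m^{-1}\big(\log|s|+(1-t)\lambda_0+t\lambda_1\big),\qquad 0\ne s\in H^0(mL),\quad\lambda_i\in\bbr,$$
where base points are allowed. A \emph{psh segment} is a pointwise limit on $[0,1]\times\Xd$ of a net of Fubini--Study segments. Fubini--Study and psh \emph{metrics} are defined in the same way, without the variable $t$. A psh segment $\phi_t$ is \emph{maximal} if it dominates every psh segment $\psi_t$ with $\psi_0\le\phi_0$ and $\psi_1\le\phi_1$. The energy $E$ is defined in Section \ref{s:energy}, and $\cE^1(L)$ is the set of psh metrics with $E>-\infty$.

\paragraph{Theorem A.} \emph{Let $L$ be a line bundle on $X$ with a nonzero plurisection, for instance a big line bundle. For $\phi_0,\phi_1\in\cE^1(L)$, there is a largest psh metric $P(\phi_0,\phi_1)$ below both, and it has finite energy. Set}
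$$d_1(\phi_0,\phi_1)=E(\phi_0)+E(\phi_1)-2E(P(\phi_0,\phi_1)).$$
\begin{enumerate}\itshape
\item $(\cE^1(L),d_1)$ is a complete metric space.
\item There is a maximal psh segment $\phi_t$ joining $\phi_0$ to $\phi_1$, and it lies in $\cE^1(L)$.
\item We have $d_1(\phi_t,\phi_{t'})=|t-t'|\,d_1(\phi_0,\phi_1)$. The distance between two maximal segments is a convex function of $t$.
\item The energy is affine along $\phi_t$, and along no other psh segment with the same endpoints.
\end{enumerate}

For ample $L$, our space is the completion of the one in \cite{Reb}. Under continuity of envelopes the spaces and their geodesics coincide (Section \ref{s:ample}). Without that hypothesis the class of metrics has to be enlarged: Example \ref{ex} shows that (4) fails for the classical class on a nodal cubic.

\paragraph{The Mabuchi functional.} Assume now that $L$ is ample, that $X$ is geometrically normal, and that $K_X$ is $\bbq$-Cartier. After extending scalars to a fixed algebraically closed, non-trivially valued field, $K_X$ carries a canonical lower semicontinuous (lsc) metric $\kappa$. It is given by Temkin's K\"ahler seminorm \cite{Tem}, and plays the role of the log discrepancy. The Mabuchi functional $M$ is defined by the Chen--Tian formula, with entropy $\int\kappa\,\MA(\phi)$; see Section \ref{s:mab}. For this to make sense we assume:
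\begin{equation}\tag{LC}\kappa\text{ is bounded below by a continuous metric on }K_X.\end{equation}
This holds if $X$ is smooth. It also holds if $X$ is geometrically log canonical and has a log resolution, hence for all log canonical $X$ when $\operatorname{char}\K=0$, whatever the residue characteristic.

\paragraph{Theorem B.} \emph{Under these assumptions, $M:\cE^1(L)\to\bbr\cup\{+\infty\}$ is lsc, and it is convex along every maximal psh segment. In particular, statements (1)--(4) of Theorem A remain true when $\cE^1(L)$ is replaced by any sublevel set $\{M\le c\}$.}

\medskip
The closest earlier result is \cite[Example 4.7.5]{Reb21}, which gives this convexity for smooth varieties over the trivially valued field $\mathbb C$, assuming the entropy approximation conjecture. That case is now within reach of the work on the Yau--Tian--Donaldson conjecture surveyed in \cite{BJ26}, and we claim no novelty for it. Those arguments pass through complex geodesics. Ours is algebraic, and covers non-trivial valuations, positive and mixed characteristic, and log canonical singularities. We do not treat the Mabuchi functional of a non-ample line bundle.

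\paragraph{Strategy of proof.} For Theorem A we use the geodesics of graded norms of \cite{Reb,BLXZ}, with the divisorial norms of \cite{BJ21} as endpoints. Continuity of envelopes is replaced by two estimates obtained by multiplying by a peak section. At a single valuation this device is known; see the proof that volumes detect Fubini--Study functions in \cite[\S1]{RW}, and the references there.

For Theorem B, we express $M(\phi)$ as the derivative at $\e=0$ of the energy of the envelope of $\phi+\e\kappa$. Similar approximations of the entropy are due to Berman and are used in \cite{DZ}. Convexity then comes from the following analogue of the Berndtsson--P\u aun theorem \cite{BP}, and from its singular version, Theorem \ref{t:pos}.

\paragraph{Theorem C.} \emph{Let $\K$ be algebraically closed and non-trivially valued, let $X$ be smooth, and let $L$ and $K_X+L$ be ample. If $\phi_t$ is a basepoint-free Fubini--Study segment on $L$, then}
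$$t\mapsto\sup\{u\text{ Fubini--Study on }K_X+L,\ u\le\phi_t+\kappa\}$$
\emph{is a psh segment.}

\medskip
The proof iterates a summation formula, much as \cite{BP} iterates an extension theorem. The model is Musta\c t\u a's formula for multiplier ideals \cite{Mus}, whose relevance to convexity was found in \cite{XZ,BLXZ}. Kodaira vanishing is not available, but we show that the Jacobian of a projection to $\bbp^d$ kills the obstruction. This is inspired by the theorem of Hochster and Huneke that Jacobians are test elements, and it relies on \cite{And,Bha18,Bha20}.

\paragraph{Organization of the article.} Section 1 deals with graded norms, and Section 2 proves Theorem A. Section 3 studies $\kappa$. Theorems C and B are proved in Sections 4 and 5.

\section*{Notation.}

Varieties are projective and geometrically integral, and $d=\dim X\ge1$. Line bundles and metrics are written additively, and notions extend to $\bbq$-line bundles by homogeneity. A continuous reference metric $\phi_\rf$ on $L$ identifies metrics with functions. The letter $\Sigma$ denotes a nonempty finite subset of $\Xd$; such sets are directed by inclusion. We fix a point $x_0\in\Xd$. Norms are ultrametric, and $\vee$ denotes a maximum.

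\section{Bounded graded norms.}

\subsection{Volumes and norm geodesics.}\label{s:norms}

Put $R_m=H^0(mL)$ and $h_m=\dim R_m$. Replacing $L$ by a multiple, we assume $R_1\neq0$. A \emph{graded norm} will be a submultiplicative family $\zeta=(\zeta_m)$ of norms on the $R_m$ such that $|\log\zeta_m/\zeta^\rf_m|=O(m)$, where $\zeta^\rf$ is the sup-norm of $\phi_\rf$.

For $x\in\Xd$ we have the Izumi inequality
\begin{equation}\label{izumi}\zeta^\rf_m(s)\le e^{C_xm}|s|(x),\qquad s\in R_m.\end{equation}
For ample $L$ this is the submean value property \cite[\S1]{BJ23}, applied to a Monge--Amp\`ere measure with an atom at $x$. The general case follows on multiplying $s$ by the $m$-th powers of a basis of sections of a sufficiently ample bundle. Hence every $c:\Sigma\to\bbr$ defines a graded norm, and every graded norm defines a psh metric:
$$\N_\Sigma(c)(s)=\max_{x\in\Sigma}|s|(x)e^{-mc(x)},\qquad \FS(\zeta)=\sup_{m\ge1,\ 0\ne s\in R_m}\frac1m\log\frac{|s|}{\zeta(s)}.$$
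We set
$$\vol\zeta=\lim_m\frac1{mh_m}\log\frac{\det\zeta_m^\rf}{\det\zeta_m},\qquad d_1(\zeta,\zeta')=\vol\zeta+\vol\zeta'-2\vol(\zeta\vee\zeta').$$
The limit exists by Lemma \ref{l:fujita}, and $d_1$ is a semidistance by \cite[\S3]{BE}.

The \emph{norm geodesic} $\zeta^t$ between $\zeta^0$ and $\zeta^1$ is, in each degree, the largest norm below the function $(\zeta^0)^{1-t}(\zeta^1)^t$. By \cite[\S2]{Reb}, it has the following properties:
\begin{itemize}
\item $\zeta^t$ is a graded norm, increasing in the endpoints;
\item $\vol\zeta^t$ is affine, and $d_1(\zeta^t,\zeta^{t'})=|t-t'|d_1(\zeta^0,\zeta^1)$;
\item the distance between two norm geodesics is convex.
\end{itemize}
The proofs there proceed degree by degree and do not use ampleness.

Write $E_\Sigma(c)=\vol\N_\Sigma(c)$. This is increasing and $1$-Lipschitz in $c$, decreasing in $\Sigma$, and $E_{\{x\}}(c)=c(x)+\mathrm{const}$. It is also \emph{concave} in $c$, because $\N_\Sigma((1-t)c_0+tc_1)$ lies below the norm geodesic between the $\N_\Sigma(c_i)$.

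\subsection{Approximation by divisorial norms.}

The next lemma uses the method of \cite{WN,CM}.

\begin{lemma}\label{l:fujita}
We have $h_m\sim\gamma m^n$ for some $\gamma>0$ and $0\le n\le d$, and $\vol\zeta$ exists for every graded norm $\zeta$. Given $\e>0$, there are $\Sigma$ and $c$ such that, for all sufficiently divisible $m$,
$$|\log\N_\Sigma(c)/\zeta|\le\e m$$
on a subspace $V_m\subset R_m$ of codimension at most $\e h_m$.
\end{lemma}

\begin{proof}
Relative spectra, symmetric powers and quotients of norms commute with ground field extension \cite[\S\S1--2]{BE}. We may therefore begin over an algebraically closed, non-trivially valued field.

Fix coordinates $z$ and a trivialization of $L$ at a smooth point. Order monomials by degree, then lexicographically. Call $s\in R_m$ \emph{$\alpha$-monic} if $s=z^\alpha+$ higher terms, and let $\Gamma_m$ be the set of exponents that occur. Then $\#\Gamma_m=h_m$ and $|\alpha|=O(m)$. Put
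$$\Phi(m,\alpha)=-\log\inf\{\zeta(s):s\in R_m\text{ is $\alpha$-monic}\}.$$
This function is superadditive, and is at most $Cm$ by Cauchy's estimate. The sum $\sum_\alpha\Phi(m,\alpha)$ is $-\log\det\zeta_m$, evaluated on a monic basis.

We use Khovanskii's theorem \cite[\S1]{KK}. Given a semigroup in $\bbz^r$ and a compact subset $Q'$ of the relative interior of its cone, some finitely generated subsemigroup contains all points of the generated group that lie in $\bbr_+Q'$ and are far from the origin. It implies that $h_m\sim\gamma m^n$, and that the sets $\Gamma_m/m$ equidistribute in the $n$-dimensional Okounkov body $\Delta$.

Apply it to $\hat\Gamma=\{(m,\alpha,l):m\ge1,\ \alpha\in\Gamma_m,\ l\in\bbz,\ l\le\Phi(m,\alpha)\}$. The slice $m=1$ of its closed cone is the hypograph of a concave function $G$, and $\Phi(m,\alpha)\le mG(\alpha/m)+1$. Fix $\delta>0$ and a compact subset $Q$ of the relative interior of $\Delta$. We obtain a finite set $F\subset\hat\Gamma$ such that $(m,\alpha,\lfloor mG(\alpha/m)-m\delta\rfloor)$ is a sum of elements of $F$ whenever $m\gg0$ and $\alpha\in\Gamma_m\cap mQ$. Thus $\Phi(m,\alpha)/m-G(\alpha/m)\to0$ uniformly on $Q$. The functions $\Phi$ of two graded norms differ by $O(m)$, so the volume exists.

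For each $(k,\alpha,l)\in F$ choose an $\alpha$-monic section in $R_k$ of norm at most $e^{\delta-l}$. Choose $j$ such that every monomial in these sections, of degree divisible by $j$, is a product of monomials of degree $j$. Let $S$ be the algebra generated by $R_j$, and let $\zeta'\ge\zeta$ be the quotient norm on $S$ induced by $\zeta_j$.

For large $m$ divisible by $j$ and $\alpha\in\Gamma_m\cap mQ$, we get $\alpha$-monic sections $s_\alpha\in S_m$ with $\zeta'(s_\alpha)\le e^{3\delta m-\Phi(m,\alpha)}$. On their wedge product, $\det\zeta'\le\prod\zeta'(s_\alpha)$ and $\det\zeta\ge\prod e^{-\Phi(m,\alpha)}$. So the relative spectrum of $\zeta'$ and $\zeta$ on their span is nonnegative, with mean at most $3\delta m$. If $\delta$ is small and $Q$ is large, the min-max principle shows that the spectrum on $S_m$ has at least $(1-\e)h_m$ entries below $\e m/2$.

We now return to $\K$. There is a subspace $V_m\subset S_m$ of the required dimension on which $\zeta\le\zeta'\le e^{\e m}\zeta$. This remains true if $\zeta'$ is generated by a slightly larger, diagonalizable norm on $R_j$, with weights in $|\K^\times|^\bbq$ (in $e^\bbq$ if the valuation is trivial). The completion of $S$ is then a reduced affinoid algebra, so $\zeta'$ is equivalent to its spectral norm \cite[Proposition 2.1.4]{Ber}. The spectral norm is the sup-norm of a model metric on $\operatorname{Proj}S$, so it is computed at finitely many divisorial points. These extend to divisorial points of $X$, which gives $\Sigma$ and $c$.
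\end{proof}

\begin{lemma}[Peak sections]\label{l:peak}
Assume that $\K$ is non-trivially valued. Given $\zeta$, $\Sigma$ and $\eta>0$, for all sufficiently divisible $m$ there is $0\ne\sigma\in R_m$ with $|\sigma|\ge e^{m(\FS(\zeta)-\eta)}\zeta(\sigma)$ on $\Sigma$.
\end{lemma}

\begin{proof}
For each $x\in\Sigma$, choose $\sigma_x$ satisfying the inequality at $x$, with $\eta/2$. Taking powers, we give these sections the same large degree. Fix $\varpi\in\K$ with $0<|\varpi|<1$, and rescale so that $|\varpi|\le\zeta(\sigma_x)\le1$. Choose successively integers $0\le j_x\le(\#\Sigma)^2$ such that the $\varpi^{j_x}\sigma_x$ have distinct absolute values at each point of $\Sigma$. If the degree is large enough, their sum and its powers have the required property.
\end{proof}

If $\K$ is trivially valued, we use this lemma after extending scalars to $\K((\varpi))$ and replacing each point by its Gauss extension. This commutes with $\N_\Sigma$, and changes neither volumes nor the values of $\FS(\zeta)$ on $\Sigma$.

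\section{Geodesics between metrics of finite energy.}

\subsection{The energy.}\label{s:energy}

Psh metrics and psh segments are stable under pointwise limits and suprema, provided the result is finite. We have
\begin{gather}
\FS(\zeta)\le c\text{ on }\Sigma\iff\N_\Sigma(c)\le\zeta,\label{gal1}\\
\phi\text{ psh and }\phi\le c\text{ on }\Sigma\ \Longrightarrow\ \phi\le\FS(\N_\Sigma(c)).\label{gal2}
\end{gather}
To check \eqref{gal2} at a point $x$, approximate $\phi$ on $\Sigma\cup\{x\}$ by a Fubini--Study metric. It follows that $\FS(\N_\Sigma(\phi))$ decreases to $\phi$ as $\Sigma$ grows. We define
$$E(\phi)=\inf_\Sigma E_\Sigma(\phi).$$
The functional $E$ is increasing and continuous along decreasing nets. Since $E(\phi)\le\phi(x)+\mathrm{const}$, a decreasing net with bounded energy has a limit in $\cE^1(L)$.

\begin{prop}\label{p:vol}
For every graded norm $\zeta$ we have $E(\FS(\zeta))=\vol\zeta$.
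\end{prop}

\begin{proof}
Let $\phi=\FS(\zeta)$. By \eqref{gal1}, $E(\phi)\ge\vol\zeta$. Fix $\e>0$, take $\Sigma,c,V_m$ from Lemma \ref{l:fujita}, and take a peak section $\sigma\in R_m$ with $\eta=\e$. Suppose that $f\in V_m$ and $\sigma f\in V_{2m}$. At a point of $\Sigma$ computing $\N_\Sigma(c)(f)$, we have
\begin{align*}
e^{-2\e m}\zeta(f)^2\le \N_\Sigma(c)(f)^2&=|f|e^{-m\phi}\cdot|f|e^{m\phi-2mc}\\
&\le\N_\Sigma(\phi)(f)\cdot e^{\e m}\frac{\N_\Sigma(c)(\sigma f)}{\zeta(\sigma)}\le e^{3\e m}\,\N_\Sigma(\phi)(f)\,\zeta(f).
\end{align*}
Put $\Sigma'=\Sigma\cup\{x_0\}$. We have shown that $\zeta\le e^{5\e m}\N_{\Sigma'}(\phi)$ on a subspace of codimension at most $\e(h_m+h_{2m})$. On all of $R_m$ we have $\zeta\le e^{Cm}\N_{\{x_0\}}(\phi)\le e^{Cm}\N_{\Sigma'}(\phi)$, with $C$ independent of $\e$. Hence $E_{\Sigma'}(\phi)\le\vol\zeta+5\e+C(1+2^n)\e$.
\end{proof}

\begin{prop}\label{p:unif}
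Let $\phi\le\phi'$ belong to $\cE^1(L)$. For every $\Sigma$ and every integer $q\ge1$,
$$E_\Sigma(\phi')-E_\Sigma(\phi)\le q^n\big(E(\phi')-E(\phi)\big)+q^{-1}\big(E_\Sigma(\phi')-E(\phi')\big).$$
\end{prop}

\begin{proof}
Take $\Sigma'\supset\Sigma$, and put $\zeta=\N_{\Sigma'}(\phi)$, $\zeta'=\N_{\Sigma'}(\phi')$ and $c=q\phi-(q-1)\phi'$. Let $\sigma\in R_m$ be a peak section for $\zeta'$. Since $\FS(\zeta')\ge\phi'$, every $f\in R_m$ satisfies
$$\zeta'(\sigma^{q-1}f)\le\zeta'(\sigma)^{q-1}\zeta'(f),\qquad\zeta(\sigma^{q-1}f)\ge e^{-qm\eta}\zeta'(\sigma)^{q-1}\N_\Sigma(c)(f).$$
As $\zeta\ge\zeta'$, the ratio $\det\zeta/\det\zeta'$ on $R_{qm}$ is at least the same ratio on $\sigma^{q-1}R_m$. Therefore
$$q^{n+1}(\vol\zeta'-\vol\zeta)\ge\vol\zeta'-E_\Sigma(c)-q\eta.$$
Let $\eta\to0$ and let $\Sigma'$ grow. The result follows because $E_\Sigma(c)\le qE_\Sigma(\phi)-(q-1)E_\Sigma(\phi')$, by concavity.
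\end{proof}

\begin{corollary}\label{c:mono}
(i) If $\phi\le\phi'$ in $\cE^1(L)$ have the same energy, then $\phi=\phi'$.

(ii) An increasing net $(\phi_j)$ in $\cE^1(L)$ with bounded energy has a finite limit $\phi$, and $E(\phi_j)\to E(\phi)$.
\end{corollary}

\begin{proof}
For (i), take $\Sigma=\{x\}$ and let $q\to\infty$. For (ii), taking $\Sigma=\{x\}$ and $q=2$ shows that $\phi_j(x)$ is bounded above. Let $E_\infty=\lim E(\phi_j)$, and apply the proposition to $\phi_j\le\phi_k$. Passing to the limit in $k$ gives
$$E_\Sigma(\phi)\le E_\Sigma(\phi_j)+q^n(E_\infty-E(\phi_j))+C/q$$
for all $\Sigma\ni x_0$, with $C=E_{\{x_0\}}(\phi)-E_\infty$. Take the limit in $\Sigma$, then in $j$, then in $q$.
\end{proof}

\subsection{Proof of Theorem A.}

\paragraph{The distance.} Let $c=\min(\phi_0,\phi_1)$. Since $\N_\Sigma(c)=\N_\Sigma(\phi_0)\vee\N_\Sigma(\phi_1)$,
$$d_1(\N_\Sigma(\phi_0),\N_\Sigma(\phi_1))=E_\Sigma(\phi_0)+E_\Sigma(\phi_1)-2E_\Sigma(c).$$
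The nets $\N_\Sigma(\phi_i)$ are monotone and their volumes converge, so they are Cauchy. Hence $E_\Sigma(c)$ is bounded below. By Proposition \ref{p:vol}, $\FS(\N_\Sigma(c))$ decreases to a psh metric of energy $\inf_\Sigma E_\Sigma(c)$. By \eqref{gal1} and \eqref{gal2}, this limit is $P(\phi_0,\phi_1)$. Thus
\begin{equation}\label{dist}d_1(\phi_0,\phi_1)=\lim_\Sigma d_1(\N_\Sigma(\phi_0),\N_\Sigma(\phi_1)).\end{equation}
This gives the triangle inequality, and Corollary \ref{c:mono}(i) shows that $d_1$ separates points. Proposition \ref{p:vol} also gives $d_1(\zeta,\N_\Sigma(\FS\zeta))\to0$. So $\FS$ preserves $d_1$, by \eqref{dist}.

\paragraph{Completeness.} We follow the scheme of \cite{Dar}. Suppose that $d_1(\phi_j,\phi_{j+1})\le2^{-j}$. The quantity
$$D(\phi,\psi)=E(\phi)-E(P(\phi,\psi))=\tfrac12\big(d_1(\phi,\psi)+E(\phi)-E(\psi)\big)$$
satisfies the triangle inequality, and vanishes if $\phi\le\psi$. With $\psi_{j,k}=P(\phi_j,\dots,\phi_k)$, we get
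$$E(\psi_{j,k})-E(\psi_{j,k+1})=D(\psi_{j,k},\phi_{k+1})\le D(\phi_k,\phi_{k+1})\le2^{-k}.$$
So $\psi_{j,k}$ decreases to some $\psi_j\in\cE^1(L)$ with $d_1(\psi_j,\phi_j)\le2^{1-j}$. The sequence $(\psi_j)$ increases, and converges by Corollary \ref{c:mono}(ii). This proves (1).

\paragraph{Geodesics.} Let $\zeta_\Sigma^t$ be the norm geodesic between the $\N_\Sigma(\phi_i)$, and let $\phi_t^\Sigma=\FS(\zeta_\Sigma^t)$. A multiple of the norm $|\cdot|(x)$ lies below $\zeta^t_\Sigma$ exactly when it lies below $(\zeta^0_\Sigma)^{1-t}(\zeta^1_\Sigma)^t$. Therefore
\begin{equation}\label{seg}\phi^\Sigma_t=\sup_{m,s}m^{-1}\big(\log|s|-(1-t)\log\zeta^0_\Sigma(s)-t\log\zeta^1_\Sigma(s)\big).\end{equation}
This is a psh segment. It dominates every Fubini--Study segment whose endpoints lie below $\phi_0$ and $\phi_1$ on $\Sigma$. Approximating on finite sets, we see that it dominates every such psh segment.

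The net $\phi_t^\Sigma$ decreases, and $E(\phi^\Sigma_t)=(1-t)E_\Sigma(\phi_0)+tE_\Sigma(\phi_1)$ by Proposition \ref{p:vol}. Its limit $\phi_t$ is thus a maximal psh segment from $\phi_0$ to $\phi_1$, with affine energy. This proves (2). Since $d_1(\phi_t^\Sigma,\phi_t)\to0$ and $\FS$ preserves $d_1$, (3) follows from the properties of norm geodesics. Finally, a psh segment with the same endpoints and affine energy lies below $\phi_t$ and has the same energy. It equals $\phi_t$ by Corollary \ref{c:mono}(i). \qed

\medskip
We record two consequences. The restriction of a maximal segment to a subinterval is maximal. Also, every psh segment $\psi_t$ with endpoints in $\cE^1(L)$ satisfies
\begin{equation}\label{Econv}E(\psi_t)\le(1-t)E(\psi_0)+tE(\psi_1).\end{equation}

\subsection{The ample case.}\label{s:ample}

Let $L$ be ample, let $\cH$ be the set of basepoint-free Fubini--Study metrics, and take $\phi_\rf\in\cH$. Each $\FS(\zeta)$ is the limit of an increasing net in $\cH$. So $\cH$ is dense in $\cE^1(L)$, by Corollary \ref{c:mono}(ii).

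An element of $\cH$ is the image under $\FS$ of its sup-norm. By Proposition \ref{p:vol} and \cite[Theorem 9.15]{BE}, $E$ and $d_1$ therefore agree on $\cH$ with the Monge--Amp\`ere energy and the distance of \cite{Reb}. The psh metrics of \cite{Reb}, which we call \emph{classical}, are the decreasing limits on $X\an$ of elements of $\cH$. They are determined by their values on $\Xd$, so those of finite energy form a dense subspace of $\cE^1(L)$. Under continuity of envelopes this subspace is complete (see \cite[Theorem 12.8]{BJ22} and \cite[\S2.7]{Reb25}), and its geodesics are ours by Theorem A(4).

Ground field extension commutes with $\FS$ and preserves volumes, distances and norm geodesics. By density, it induces an isometric embedding of the spaces $\cE^1$ which preserves maximal segments.

\begin{example}\label{ex}
Take $q\in\K$ with $|q|>1$. Let $X$ be $\bbp^1$ with the points $0$ and $q$ identified. Let $L$ be the ample bundle such that $H^0(mL)$ consists of the polynomials $p$ of degree at most $m$ with $p(q)=q^mp(0)$. On $\bbp^1$, the segment
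$$\phi_t=\tfrac12\log\max(1,|q|^t|z|,|q|^{-t}|z|^2)$$
has affine energy, since $E(\phi_t)-E(\phi_0)=\frac t8\log|q|$. Its endpoints come from basepoint-free Fubini--Study metrics on $X$. Indeed, with $p_1=1+z^2-z/q$, $p_2=z-z^2/q$ and $p_3=1+(q-q^{-1})z$, we have
$$2\phi_0=\log\max(|p_1|,|p_2|),\qquad4\phi_1=\log\max(|p_2^2|,|p_3^2|,|qp_2|).$$
A classical psh segment on $X$ with these endpoints and affine energy would pull back to $\phi_t$. But classical psh metrics on $X$ satisfy $\phi(q)=\phi(0)+\log|q|$, whereas $\phi_{1/2}(0)=0$ and $\phi_{1/2}(q)=\frac34\log|q|$. So no such segment exists.
\end{example}

\section{The canonical metric.}

From now on $\K$ is algebraically closed and non-trivially valued, $X$ is normal, and $K_X$ is $\bbq$-Cartier. By Section \ref{s:ample}, this case suffices for Theorem B.

\subsection{Definition and Jacobians.}

For $x\in X_{\mathrm{reg}}\an$, put
$$\kappa(x)=\sup\log|df_1\wedge\dots\wedge df_d|(x),$$
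where the $f_i$ range over rational functions regular at $x$ with $|f_i|(x)\le1$. This is a metric on $K_X$ with values in $\bbr\cup\{+\infty\}$, and $|\Omega|e^{-\kappa}$ is the K\"ahler seminorm \cite{Tem} of a $d$-form $\Omega$.

Suppose that $x$ corresponds to a generic point of the reduced special fibre of a model $\cX$. Then $\cX$ is smooth at that point, and its local ring there is the valuation ring of $x$. Hence
\begin{equation}\label{kdiv}\kappa(x)=\log|\Omega|(x)\quad\text{for a local generator $\Omega$ of }\Omega^d_{\cX/\K^\circ}.\end{equation}

A \emph{projection} is a finite separable morphism $a=[a_0:\dots:a_d]:X\to\bbp^d$. Put $H_a=-a^*K_{\bbp^d}$, with the metric $\rho_a=(d+1)\max_i\log|a_i|$. Let $J_a\in H^0(K_X+H_a)$ be the Jacobian, and set $\chi_a=\log|J_a|-\rho_a$. Then
\begin{equation}\label{ksup}\kappa=\sup_a\chi_a\quad\text{on }X\an_{\mathrm{reg}}.\end{equation}
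Indeed, if $|a_0|(x)$ is the largest of the $|a_i|(x)$, then $\chi_a(x)=\log|df_1\wedge\dots\wedge df_d|(x)$ with $f_i=a_i/a_0$. Conversely, any $f_1,\dots,f_d$ can be written in this way using sections of a very ample bundle, and a small general perturbation of these sections is a projection. In particular $\kappa$ is lsc.

\subsection{Approximation by divisorial points.}

\begin{lemma}\label{l:div}
For $x\in X\an_{\mathrm{reg}}$ we have $\kappa(x)=\liminf\kappa(y)$, as $y\in\Xd$ tends to $x$.
\end{lemma}

\begin{proof}
We may assume that $\kappa(x)<\infty$. Then $x$ is an absolute value on $\K(X)$: otherwise some \'etale coordinate vanishes at $x$, and rescaling it gives $\kappa(x)=\infty$. Let $O\subset\K(X)$ be its valuation ring. Fix $\varpi\in\K$ with $0<|\varpi|<1$, and choose $f_i\in O$ with
$$\log|df_1\wedge\dots\wedge df_d|(x)>\kappa(x)+\log|\varpi|.$$

Since $\K$ is algebraically closed, the cotangent complex $\mathbb L_{O/\K^\circ}$ is a torsion-free module in degree $0$ \cite[Theorems 6.5.8 and 6.5.20]{GR}. By Cramer's rule, $\varpi\,\Omega_{O/\K^\circ}\subset\bigoplus O\,df_i$. So, with $B=\K^\circ[f_1,\dots,f_d]$, the complex $\mathbb L=\mathbb L_{O/B}$ is a module killed by $\varpi$.

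Make $C=O[z_1,\dots,z_d]$ a $B$-algebra by $f_i\mapsto f_i+\varpi^3z_i$. We claim that for every $k\ge3$ there is a $B$-algebra map $T:O\to C/\varpi^k$ congruent to the inclusion modulo $\varpi^2$. For $k=3$ take the inclusion. Given $T$, the obstruction to lifting it to $C/\varpi^{2k}$ lies in $\operatorname{Ext}^1_O(\mathbb L,\varpi^kC/\varpi^{2k}C)$ \cite[III.2.2]{Ill}. Its image under
$$\varpi^kC/\varpi^{2k}C\to\varpi^{k-1}C/\varpi^{2k-2}C$$
is the obstruction to lifting $T\bmod\varpi^{k-1}$ to $C/\varpi^{2k-2}$. The displayed map is $\varpi$ times an $O$-linear map, so this image is zero. As $2k-2>k$, the claim follows.

Write $\K(X)=\K(f)(w)$ with $w\in O$, and let $P(f,w)=0$ be its irreducible separable equation, with coefficients in $\K^\circ$. Among absolute values on $\K(X)$, a basic neighbourhood of $x$ is defined by asking finitely many nonzero quantities $|p_j(f,w)|$ to be close to their values at $x$, where the $p_j$ are polynomials over $\K^\circ$. We include $p_1=\partial P/\partial w$.

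Take $k$ so large that $|\varpi|^k<|p_1p_j|(x)$ for all $j$, and let $W\in O[z]$ lift $T(w)$. For the Gauss norm on $O[z]$ we have
$$\|P(f+\varpi^3z,W)\|\le|\varpi|^k,\qquad\|p_j(f+\varpi^3z,W)-p_j(f,w)\|<|p_j(f,w)|.$$
To see the second inequality, apply $T$ to $p_j(f,w)/c$, where $c\in\K^\circ$ is chosen so that $|\varpi|<|p_j(f,w)/c|\le1$.

Consider these inequalities, the integrality of $f$ and $W$, and the conditions defining the neighbourhood. They are finitely many inequalities between absolute values of rational functions. As they hold at $x$, they hold at some point of $X(\K)$, by model completeness of algebraically closed valued fields. Evaluate all coefficients at that point, and let $b$ be the value of $f$. Newton's method in $\K\langle z\rangle$ corrects $W$ to a root $W'$ of $P(b+\varpi^3z,\cdot)$, without changing the norms of the $p_j$.

The substitution $f\mapsto b+\varpi^3z$, $w\mapsto W'$ embeds $\K(X)$ in the fraction field of $\K\langle z\rangle$. The Gauss norm then defines a divisorial point $y$ in our neighbourhood. Since the derivations $\partial/\partial z_i$ do not increase the Gauss norm,
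$$\kappa(y)\le\log|df_1\wedge\dots\wedge df_d|(y)-3d\log|\varpi|.$$
Hence $\liminf\kappa(y)\le\kappa(x)-3d\log|\varpi|$, and we let $|\varpi|\to1$.
\end{proof}

We extend $\kappa$ to $X\an$ by the formula of Lemma \ref{l:div}. Then an inequality $v\le\kappa$, with $v$ continuous and $[-\infty,\infty)$-valued, holds on $X\an$ as soon as it holds on $\Xd$.

Forms $d\log z_1\wedge\dots\wedge d\log z_d$ have K\"ahler seminorm at most $1$. If $X$ is log canonical and has a log resolution, local pluricanonical generators pull back to regular multiples of powers of such forms. This gives (LC), as stated in the introduction. We assume (LC) from now on.

\section{Positivity of adjoint segments.}

\subsection{A vanishing lemma.}

We use two theorems.
\begin{itemize}
\item[(S)] If $B$ is a regular Noetherian ring and $\cZ\to\operatorname{Spec}B$ is proper and surjective, then $B\to R\Gamma(\cZ,\cO)$ splits. This is the derived form \cite{Bha18} of the direct summand theorem \cite{And}.
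\item[(V)] Let $(T,\mathfrak m)$ be an excellent local ring of residue characteristic $p>0$. Let $\cY$ be integral and proper over $T$, and let $\mathcal N$ be a big and semiample line bundle on $\cY$. For $i<\dim\cY$, each class in $H^i_{\mathfrak m}R\Gamma(\cY,\mathcal N^{-1})$ dies on a finite cover of $\cY$ (\cite{Bha20}, \cite[Corollary 3.7]{BMP}).
\end{itemize}

Let $T$ be a regular local ring, essentially of finite type over $\bbz$, and put $\bbp=\bbp^d_T$. Let $a:\cY\to\bbp$ be projective, surjective and generically \'etale, with $\cY$ normal and integral. The dualizing complex $\omega^\bullet=a^!\omega_{\bbp/T}$ lies in degrees $\ge0$. The sheaf $\omega=\mathcal H^0(\omega^\bullet)$ is reflexive, and equals $\Omega^d_{\cY/T}$ on the smooth locus. Put $\mathcal G=a^*\omega_{\bbp/T}$.

\begin{lemma}\label{l:van}
Pullback of forms defines a map $J:\mathcal G\to\omega$. If $\cD$ is a big and semiample $\bbq$-Cartier $\bbq$-divisor on $\cY$, then
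$$J:H^1(\cY,\mathcal G(\lfloor\cD\rfloor))\to H^1(\cY,\omega(\lceil\cD\rceil))$$
is zero.
\end{lemma}

\begin{proof}
\emph{Step 1. For every alteration $\pi:\cY'\to\cY$, the map $J:\mathcal G\to\omega^\bullet$ exists and factors through $R\pi_*\pi^*\mathcal G$.}

Choose a finite normal extension $F$ of the function field of $\bbp$ containing that of $\cY'$. Extend each embedding $\iota$ of the function field of $\cY$ in $F$, over that of $\bbp$, to the function field of $\cY'$. There is an alteration $b:\cZ\to\bbp$ with function field $F$ on which these extensions define $\bbp$-morphisms $q_\iota:\cZ\to\cY'$.

The map $\cO_\bbp\to Rb_*\cO_\cZ$ has a retraction $r$. To see this, apply (S) to the total space of $b^*\cO(-1)$ over $\mathbb A^{d+1}_T$, restrict to the complement of the origin, push forward to $\bbp$, and take the part of degree zero.

Now consider
$$r\circ\sum_\iota q_\iota^*:R(a\pi)_*\cO_{\cY'}\to\cO_\bbp.$$
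Its restriction to $Ra_*\cO_\cY$ is generically $\sum\iota$, the field trace. By adjunction we obtain a map $R\pi_*\pi^*\mathcal G\to\omega^\bullet$. Its restriction to $\mathcal G$ is a map of sheaves $\mathcal G\to\omega$. Since $a$ is generically \'etale, this map is generically the pullback of forms. As $\omega$ is torsion-free, this determines it.

\emph{Step 2.} Let $e=\dim\cY$ and $\cF=\cO(-\lceil\cD\rceil)$. The complex $R\mathcal Hom(\cF,\omega^\bullet)$ has lowest cohomology sheaf $\omega(\lceil\cD\rceil)$, in degree $0$. So $H^1(\omega(\lceil\cD\rceil))$ injects into $\operatorname{Ext}^1(\cF,\omega^\bullet)$. By Grothendieck and local duality, an element of the latter group is zero if it pairs to zero with every $\xi\in H^{e-1}_{\mathfrak m}R\Gamma(\cY,\cF)$.

Given $\xi$, there is an alteration $\pi$ such that $\pi^*\cD$ is Cartier and $\xi$ dies in $H^{e-1}_{\mathfrak m}R\Gamma(\cY',\cO(-\pi^*\cD))$. Indeed, first make $\cD$ Cartier on a finite cover. In residue characteristic $p$, apply (V). In residue characteristic $0$, take a resolution; the group then vanishes, by Kawamata--Viehweg vanishing and duality.

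For $\delta\in H^1(\mathcal G(\lfloor\cD\rfloor))$, the pairing of $J\delta$ with $\xi$ is the trace of $J(\delta\cup\xi)$, where $\delta\cup\xi\in H^e_{\mathfrak m}R\Gamma(\cY,\mathcal G)$. Since $\pi^*(\delta\cup\xi)=0$, this vanishes by Step 1.
\end{proof}

\subsection{A summation formula.}

In this subsection $N$ is an ample line bundle on $X$, $a$ is a projection, and $g\in H^0(N-H_a)$. Thus $gJ_a$ is a section of the reflexive sheaf $K_X+N$.

\begin{lemma}\label{l:cousin}
Let $\theta$ be a uniform limit of basepoint-free Fubini--Study metrics on $N$. Let $h\in C^0(X\an)$, and put $h^\pm=\max(\pm h,0)$. Assume that $\log|g|+\rho_a\le\theta+|h|$. Then for every $\eta>0$ we can write $gJ_a=s_++s_-$ in $H^0(K_X+N)$, with
$$\log|s_\pm|\le\theta+h^\pm+\kappa+\eta.$$
\end{lemma}

\begin{proof}
By uniform approximation, we may assume that $\theta$ is a Fubini--Study model metric and that $h$ is a model function.

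By (LC), the two norms $\sup_{\Xd}|s|e^{-\theta-h^\pm-\kappa}$ on $H^0(K_X+N)$ are finite. Each is the increasing limit of the corresponding maxima over the sets $\Sigma$. The determinants of these norms converge, so the ratios of the norms tend to $1$ uniformly. It therefore suffices to obtain the inequalities on a given finite set $\Sigma$, with $\eta=0$.

By the reduced fibre theorem, there are an integer $k\ge1$ and a projective model $\cX$ with reduced special fibre such that:
\begin{itemize}
\item the points of $\Sigma$ correspond to generic points of the special fibre;
\item $a$ extends to a morphism $\cX\to\bbp^d_{\K^\circ}$;
\item $k\theta$ is given by a globally generated line bundle;
\item $kh^\pm$ are given by effective vertical Cartier divisors, with supports $Z_\pm$.
\end{itemize}
The sets $Z_\pm$ are disjoint, since $\min(h^+,h^-)=0$.

By weak approximation, choose a rational section $e$ of $N$ with $\log|e|=\theta$ on $\Sigma$. Let $k\cD$ be the divisor of $e^k$ on $\cX$. Its support avoids the generic points attached to $\Sigma$. As $\cX$ is integrally closed in its generic fibre, the hypothesis implies that $(g/e)^k$ is a regular section of $(a^*\omega_\bbp)^k(k\cD)$ outside $Z_+\cup Z_-$.

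These data are finitely presented. They descend, together with flatness and the properties above, to a finitely generated subring $T_0\subset\K^\circ$. Take a regular alteration of $\operatorname{Spec}T_0$ \cite{dJ}. Since $\K$ is algebraically closed, $\operatorname{Spec}\K^\circ$ lifts to it. The data are thus defined over a regular local ring $T\subset\K^\circ$, essentially of finite type over $\bbz$. Let $\cY$ be the normalization of $\cX_T$. Normalizing changes neither the generic fibre nor the smooth locus.

Put $U_\pm=\cY\setminus Z_\pm$. The section $g/e$ of $\mathcal G(\lfloor\cD\rfloor)$ on $U_+\cap U_-$ is a \v Cech cocycle for this cover of $\cY$. By Lemma \ref{l:van}, its image under $J$ is a coboundary. So $gJ_a=s_++s_-$, where $s_\pm/e$ is a section of $\omega(\lceil\cD\rceil)$ on $U_\pm$. Both open sets contain the generic fibre, so $s_\pm\in H^0(K_X+N)$.

Let $x\in\Sigma$, and suppose by symmetry that $h(x)\le0$. The corresponding point of $\cY$ lies in $U_+$, in the smooth locus, and outside $\cD$. By \eqref{kdiv}, $\log|s_+|\le\theta+\kappa$ at $x$. By \eqref{ksup}, $\log|gJ_a|\le\theta+h^-+\kappa$ at $x$. So $s_-=gJ_a-s_+$ satisfies its bound too.
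\end{proof}

\begin{prop}\label{p:sum}
Let $\psi_t$ be a basepoint-free Fubini--Study segment on $N$, and let $t_0\in(0,1)$. Assume that $\log|g|+\rho_a\le\psi_{t_0}$. For every $\eta>0$, there are a finite decomposition $gJ_a=\sum s_j$ and real numbers $\tau_j$ such that
$$\log|s_j|+(t-t_0)\tau_j\le\psi_t+\kappa+\eta\qquad\text{for all }t\in[0,1].$$
\end{prop}

\begin{proof}
Put $\theta_\tau=\min_t(\psi_t-(t-t_0)\tau)$. By the minimum principle \cite[Lemma 5.2.1]{Reb} and Dini's lemma, this is a uniform limit of basepoint-free Fubini--Study metrics. It is concave and $1$-Lipschitz in $\tau$. If $\Lambda$ bounds the slopes of $\psi_t$, then $\psi_{t_0}=\max_{|\tau|\le\Lambda}\theta_\tau$.

Choose $-\Lambda=\tau_0<\dots<\tau_r=\Lambda$ with steps at most $\eta/2$, and set
$$\alpha_j=\max_{-\Lambda\le\tau\le\tau_j}\theta_\tau,\qquad\beta_j=\max_{\tau_j\le\tau\le\Lambda}\theta_\tau.$$
Then $\max(\alpha_j,\beta_j)=\psi_{t_0}$, and $\min(\alpha_j,\beta_j)=\theta_{\tau_j}$ by concavity. Apply Lemma \ref{l:cousin} with $\theta=\theta_{\tau_j}$ and $h=\alpha_j-\beta_j$. It gives $gJ_a=p_j+q_j$, with
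$$\log|p_j|\le\alpha_j+\kappa+\eta/2,\qquad\log|q_j|\le\beta_j+\kappa+\eta/2.$$
Since $\alpha_r=\psi_{t_0}$, we may take $q_r=0$.

Put $s_0=p_0$ and $s_j=p_j-p_{j-1}=q_{j-1}-q_j$ for $j\ge1$. These sections sum to $gJ_a$. We have $\alpha_0=\theta_{\tau_0}$ and $\min(\alpha_j,\beta_{j-1})\le\theta_{\tau_j}+\eta/2$. Hence $\log|s_j|\le\theta_{\tau_j}+\kappa+\eta$, which is the assertion.
\end{proof}

\subsection{Proof of Theorem C.}

Fix finitely many projections whose Jacobians have no common zero on $X_{\mathrm{reg}}$, and an integer $r$ such that $rK_X$ is Cartier. The $r$-th powers of these Jacobians generate an ideal $\cJ$ cosupported in the singular locus. The maximum of the corresponding metrics $\chi_a$ is $r^{-1}\log|\cJ|+O(1)$.

\begin{theorem}\label{t:pos}
Assume that $L$ and $L'=K_X+L$ are ample. Let $\phi_t$ be a basepoint-free Fubini--Study segment on $L$. Let $U_t$ be the supremum of the Fubini--Study segments on $L'$ that lie below $\phi_t+\kappa$ for all $t$. Suppose that
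$$u=k^{-1}\log|\sigma|+c<\phi_{t_0}+\kappa\quad\text{on }X\an,$$
where $t_0\in(0,1)$, $c\in\bbr$, $kL'$ is Cartier and $0\neq\sigma\in H^0(kL'\otimes\cJ^{2k})$. Then $U_{t_0}\ge u$.
\end{theorem}

The path $U_t$ is a psh segment. If $X$ is smooth, then $\cJ=\cO_X$, and the theorem identifies $U_t$ with the envelope of Theorem C for $0<t<1$. The same holds at the endpoints, since $\phi_t$ is uniformly Lipschitz in $t$: for instance, if $u\le\phi_0+\kappa$, then $u-\Lambda t\le\phi_t+\kappa$ for $\Lambda$ large. So Theorem C follows.

\begin{proof}
\emph{Step 1: generating sections.} We have $u\le2\log|\cJ|+O(1)$. Near the singular locus, the fixed projections therefore give $u\le\phi_{t_0}+\max\chi_a-1$. By \eqref{ksup} and compactness, we can add finitely many projections so that $\chi=\max\chi_a$ satisfies $u\le\phi_{t_0}+\chi-3\eta$ on $X\an$, for some $\eta>0$.

Choose a metric $\phi'$ with $\phi_{t_0}-\eta\le\phi'\le\phi_{t_0}$ that is induced by a line bundle extending $L$ itself, rather than a multiple of $L$. Such metrics are dense by the lattice Stone--Weierstrass theorem, because $|\K^\times|$ is dense in $\bbr_{>0}$. Choose a model on which $\phi'$ and the $\rho_a$ are determined, and on which $L'$ extends to an ample $\bbq$-line bundle. Let $u_0$ be the metric of this extension.

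For small rational $\delta>0$, the metric $u'=(1-\delta)u+\delta u_0$ satisfies
\begin{equation}\label{uprime}u'\le\phi'+\chi-\eta.\end{equation}
Indeed, take $\delta\le1/4$. Where $u-u_0\le-B$, we have $u'-u_0\le\frac12(u-u_0)-B/4\le\log|\cJ|+O(1)-B/4$, which suffices if $B$ is large. Elsewhere it suffices that $\delta B\le\eta$.

Take $m$ with $m-1$ large and divisible, and put $N=(m-1)L'+L$, so that $K_X+N=mL'$. For each $a$, the metric $(m-1)\delta u_0+\phi'-\rho_a$ is given by a globally generated line bundle on the model. Multiply generators of this bundle by $\sigma^{(m-1)(1-\delta)/k}$. We may assume $c=0$, after decreasing $c$ slightly and rescaling $\sigma$. We obtain finitely many $g\in H^0(N-H_a)$ with
$$\max_g\log|g|+\rho_a=(m-1)u'+\phi'.$$
By \eqref{uprime},
\begin{equation}\label{gen}\max_{a,g}\log|gJ_a|=(m-1)u'+\phi'+\chi\ge mu'+\eta.\end{equation}

\emph{Step 2: iteration.} Call $C\ge0$ \emph{admissible} if there is a basepoint-free Fubini--Study segment $v_t$ on $L'$ with
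$$v_{t_0}\ge u',\qquad v_t\le\phi_t+\kappa+C\quad\text{for all }t.$$
By (LC), a constant segment shows that some $C$ is admissible.

Given such a $v_t$, put $\psi_t=(m-1)v_t+\phi_t$. Each $g$ satisfies $\log|g|+\rho_a\le\psi_{t_0}$, so Proposition \ref{p:sum} decomposes each $gJ_a$. Define
$$v'_t=m^{-1}\max\big(\log|s_j|+(t-t_0)\tau_j-\eta\big),$$
where the maximum runs over the pieces of all these decompositions. By \eqref{gen} and the ultrametric inequality, $v'_{t_0}\ge u'$. Moreover,
$$v'_t\le m^{-1}(\psi_t+\kappa)\le\phi_t+\kappa+(1-1/m)C.$$
Taking the maximum with $u_0-B'$, for $B'$ large, makes $v_t'$ basepoint-free and preserves both bounds. So $(1-1/m)C$ is admissible.

The integer $m$ does not depend on $v_t$, so arbitrarily small constants are admissible. Hence $U_{t_0}\ge u'$, and we let $\delta\to0$.
\end{proof}

\section{Convexity of the Mabuchi functional.}

\subsection{The Mabuchi functional.}\label{s:mab}

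Let $L$ be ample. Choose a model metric $\chi_0<\kappa$ on $K_X$, and put $A=\kappa-\chi_0$, a positive lsc function. Let $\phi_\rf$ come from an ample extension of $L$ to a model on which $\chi_0$ is determined. Then $C\phi_\rf\pm\chi_0$ are basepoint-free Fubini--Study metrics for some integer $C$, which we fix.

Write $\omega=dd^c\phi_\rf$, $\vartheta=dd^c\chi_0$ and $\omega_\phi=\omega+dd^c\phi$. Let $E_\e$ and $\MA_\e$ be the normalized energy and Monge--Amp\`ere operator of $L+\e K_X$, with reference metric $\phi_\rf+\e\chi_0$. For $\phi\in\cH$, put
$$E'(\phi)=\frac{d}{d\e}\Big|_{\e=0}E_\e(\phi)=\frac1{(L^d)}\sum_{j=0}^{d-1}\int\phi\,\vartheta\wedge\omega_\phi^j\wedge\omega^{d-1-j}-d\,\frac{(K_X\cdot L^{d-1})}{(L^d)}E(\phi).$$

We use three standard facts, valid for any ample $\bbq$-line bundle without continuity of envelopes.
\begin{itemize}
\item \emph{Concavity:} $E(\psi)\le E(\phi)+\int(\psi-\phi)\MA(\phi)$ on $\cH$.
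\item \emph{Orthogonality} (\cite{BE,BGM}, in the form of \cite[\S2]{BJ23}): if $f$ is continuous, $v_0\in\cH$, $v_0<f$ and $\eta>0$, then there is $v\in\cH$ with $v_0\le v<f$ and $\int(f-v)\MA(v)<\eta$.
\item \emph{H\"older estimates} (\cite[\S3]{BJ18}, \cite[\S1 and Appendix A]{BJ23}): the functional $I(\phi,\phi')=\int(\phi-\phi')(\MA(\phi')-\MA(\phi))$ satisfies a quasi-triangle inequality. There is $\alpha>0$ such that $\int(\phi-\phi')(\MA(\psi)-\MA(\psi'))=O(I(\phi,\phi')^\alpha)$ as long as $I(\cdot,0)$ stays bounded at the four metrics.
\end{itemize}

\begin{lemma}\label{l:holder}
On $d_1$-bounded subsets of $\cH$,
$$\int|\phi-\phi'|\,\MA(\psi_1,\dots,\psi_d)=O(d_1(\phi,\phi')^\alpha).$$
\end{lemma}

\begin{proof}
Let $\zeta,\zeta'$ be the sup-norms of $\phi,\phi'$. Approximating $\FS(\zeta\vee\zeta')$ from below, we find $\rho\in\cH$ below $\phi$ and $\phi'$, with $d_1(\phi,\rho)+d_1(\phi',\rho)$ arbitrarily close to $d_1(\phi,\phi')$. The formula for the energy gives
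$$I(\phi,\rho)\le\int(\phi-\rho)\MA(\rho)\le(d+1)\,d_1(\phi,\rho),$$
and likewise for $\phi'$. Hence $I=O(d_1)$.

Let $\psi$ be the mean of the $\psi_i$. Then $\MA(\psi_1,\dots,\psi_d)\le d^d\MA(\psi)$. Also $I(\psi,0)$ is bounded, being comparable to the convex functional $\int\psi\MA(0)-E(\psi)$. Now use $|\phi-\phi'|\le(\phi-\rho)+(\phi'-\rho)$, and apply the H\"older estimate to $\MA(\psi)-\MA(\rho)$.
\end{proof}

Integrating by parts, we see that $E'(\phi)$ and $\int\psi\MA(\phi)$ are uniformly continuous on bounded subsets of $\cH$ and $\cH^2$. They extend by continuity to $\cE^1(L)$, and so does the concavity inequality. As $\cH$ spans a dense subspace of $C^0(X\an)$, the operator $\MA$ extends to a weakly continuous map from $\cE^1(L)$ to Radon probability measures. We set
$$M=\Ent+E',\qquad\Ent(\phi)=\int A\,\MA(\phi)=\sup_{g<A}\int g\,\MA(\phi),$$
where $g$ ranges over model functions. The last expression shows that $M$ is lsc.

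We say that a family $\phi^\e\in\cH$ \emph{converges fast} to $\phi\in\cE^1(L)$ if $d_1(\phi^\e,\phi)$ and $\int(\phi^\e-\phi)\MA(\phi)$ are both $o(\e)$ as $\e\to0$. Such families exist by density and continuity.

\begin{lemma}\label{l:bdd}
If $M(\phi)<\infty$, there are bounded psh metrics $\psi^\e$ converging to $\phi$ in $\cE^1(L)$, with $\limsup M(\psi^\e)\le M(\phi)$.
\end{lemma}

\begin{proof}
Let $\phi^\e$ converge fast to $\phi$. Let $\psi^\e$ be the supremum of the directed set $\mathcal V=\{v\in\cH:v<\phi^\e+\e A\}$. It is at least $\phi^\e$, and it is bounded above by \eqref{izumi}. Concavity at $\phi$ gives
\begin{equation}\label{up}E(v)-E(\phi^\e)\le\e\Ent(\phi)+o(\e)\end{equation}
uniformly for $v\in\mathcal V$. The net $\mathcal V$ converges to $\psi^\e$ by Corollary \ref{c:mono}(ii). Hence $\psi^\e\to\phi$.

Fix a model function $g<A$. By compactness, each $v_0\in\mathcal V$ satisfies $v_0<\phi^\e+\e g'$ for some model function $g'$ with $g\le g'<A$. By orthogonality and concavity, a cofinal set of $v\in\mathcal V$ therefore satisfies
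$$\e\int g\MA(v)\le\e^2+\int(v-\phi^\e)\MA(v)\le\e^2+E(v)-E(\phi^\e).$$
Together with \eqref{up}, this gives $\Ent(\psi^\e)\le\Ent(\phi)+o(1)$.
\end{proof}

\subsection{The Mabuchi functional as a derivative.}

From now on $\e=1/b$, with $b$ a large integer. Let $\cH_\e$ be the set of basepoint-free Fubini--Study metrics on $L+\e K_X$. It contains the constants.

\begin{prop}\label{p:der}
Let $\phi^\e\in\cH$ be uniformly bounded and converge fast to $\phi$.
\begin{enumerate}
\item For each model function $g$, there are uniformly bounded $u^\e\in\cH_\e$ with $u^\e<\phi^\e+\e g$ and
$$E_\e(u^\e)\ge E(\phi)+\e\Big(E'(\phi)+\int g\MA(\phi)\Big)-o(\e).$$
\item If $M(\phi)<\infty$, then any family $u^\e\in\cH_\e$ with $u^\e\le\phi^\e+\e A$ satisfies
$$E_\e(u^\e)\le E(\phi)+\e M(\phi)+o(\e).$$
\end{enumerate}
\end{prop}

\begin{proof}
For $u\in\cH_\e$, put $v=u/(1+C\e)$. Then $v\in\cH$, because $C\phi_\rf-\chi_0$ is Fubini--Study. We have $\pm\vartheta\le C\omega$ and $\omega,\omega_v\le2\omega_{v/2}$. If $u$ stays uniformly bounded, multilinear expansion therefore gives
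\begin{gather}
E_\e(u)=E(v)+\e\Big(E'(v)+C\int v\MA(v)\Big)+O(\e^2),\label{exp1}\\
|\MA_\e(u)-\MA(v)|\le O(\e)\MA(v/2).\label{exp2}
\end{gather}

(1) By orthogonality, choose $u=u^\e$ above a fixed constant such that $w=\phi^\e+\e g-u$ is positive and $\int w\MA_\e(u)\le\e^2$. Then
$$v-\phi^\e=-w+\e(g-Cv),\qquad\int w\MA(v)\le\e^2+O(\e)\int w\MA(v/2),$$
where we used \eqref{exp2}. In particular $v\le\phi^\e+O(\e)$ and $\int w\MA(v)=O(\e)$. By concavity,
$$d_1(v,\phi^\e)\le\int(\phi^\e-v)\MA(v)+O(\e)=O(\e).$$
So $v\to\phi$. Lemma \ref{l:holder} now gives $\int w\MA(v/2)=o(1)$, and hence $\int w\MA(v)=o(\e)$. Using concavity again,
$$E(v)\ge E(\phi^\e)+\e\int(g-Cv)\MA(v)-o(\e).$$
We conclude by \eqref{exp1} and continuity.

(2) Let $\tilde u$ and $\tilde v$ be the metrics constructed in (1) for $g=0$. Replacing $u=u^\e$ by $\max(u,\tilde u)$, we may assume that $v\ge\tilde v$. Then $v$ is uniformly bounded, by \eqref{izumi} at $x_0$. Integrate the inequality $(1+C\e)v\le\phi^\e+\e A$ against $\MA(\phi)$. Concavity at $\phi$ gives
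$$E(v)\le E(\phi)+\e\Big(\Ent(\phi)-C\int\phi\MA(\phi)\Big)+o(\e).$$
It follows that $d_1(v,\tilde v)=E(v)-E(\tilde v)\to0$, so $v\to\phi$. We conclude again by \eqref{exp1} and continuity.
\end{proof}

\subsection{Proof of Theorem B.}

Let $\phi_t$ be a maximal segment in $\cE^1(L)$, and let $t_0\in(0,1)$. Restrictions of maximal segments are maximal, so it suffices to prove that
\begin{equation}\label{goal}M(\phi_{t_0})\le(1-t_0)M(\phi_0)+t_0M(\phi_1)\end{equation}
when the right-hand side is finite. By Lemma \ref{l:bdd}, Theorem A(3) and lower semicontinuity, we may assume that $\phi_0$ and $\phi_1$ are bounded. Then $\phi_t\ge-B$ for some constant $B$, by maximality.

Each segment $\phi_t^\Sigma$ in \eqref{seg} is an increasing limit of basepoint-free Fubini--Study segments that are at least $-B$. We can therefore choose such segments $\phi^\e_t$ converging fast to $\phi_t$ at $t=0,t_0,1$. They are uniformly bounded above by \eqref{izumi}, since we may take $x_0\in\Sigma$.

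Let $U^\e_t$ be the supremum of the Fubini--Study segments on $L+\e K_X$ that lie below $\phi_t^\e+\e A$. It is a psh segment, and $U^\e_t\ge-B$. Its endpoints are increasing limits of elements of $\cH_\e$ below $\phi_i^\e+\e A$. By Proposition \ref{p:der}(2) and Corollary \ref{c:mono}(ii),
\begin{equation}\label{ends}E_\e(U_i^\e)\le E(\phi_i)+\e M(\phi_i)+o(\e),\qquad i=0,1.\end{equation}

Fix a model function $g<A$. Let $u^\e$ be given by Proposition \ref{p:der}(1) at $t_0$. We claim that
\begin{equation}\label{mid}E_\e(U^\e_{t_0})\ge E_\e(u^\e)-O(\e^2).\end{equation}
Put $L'=K_X+bL$, and let $\zeta$ be the sup-norm of $bu^\e$. Theorem \ref{t:pos}, applied to the segment $b\phi_t^\e$ on $bL$, shows that
$$\N_\Sigma(bU^\e_{t_0})\le\zeta\quad\text{on }H^0(kL'\otimes\cJ^{2k})$$
for every $\Sigma$. On all of $H^0(kL')$, the uniform bounds give $\N_\Sigma(bU^\e_{t_0})\le e^{O(bk)}\zeta$.

Let $\pi$ be the blow-up of $\cJ^2$, with exceptional divisor $F$. For large $b$, the class $\pi^*L'-F$ is ample. Since $X$ is normal, $\pi(F)$ has codimension at least $2$, so
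$$(\pi^*L'-F)^d=(L')^d+O(b^{d-2}).$$
Thus $H^0(kL'\otimes\cJ^{2k})$ has relative codimension $O(b^{-2})$ in $H^0(kL')$ as $k\to\infty$. It follows that $E_\Sigma(bU^\e_{t_0})\ge\vol\zeta-O(b^{-1})$, uniformly in $\Sigma$. Dividing by $b$ proves \eqref{mid}.

Now apply \eqref{Econv} to $U^\e_t$. With \eqref{ends}, \eqref{mid} and Proposition \ref{p:der}(1), it gives
\begin{multline*}
E(\phi_{t_0})+\e\Big(E'(\phi_{t_0})+\int g\MA(\phi_{t_0})\Big)\\
\le(1-t_0)\big(E(\phi_0)+\e M(\phi_0)\big)+t_0\big(E(\phi_1)+\e M(\phi_1)\big)+o(\e).
\end{multline*}
The energies cancel, by Theorem A(4). Divide by $\e$, let $\e\to0$, and take the supremum over $g<A$. This proves \eqref{goal}.

The sublevel sets of $M$ are therefore closed, and contain the maximal segment between any two of their points. This gives the last assertion of Theorem B. \qed

\begin{thebibliography}{BLXZ23}\small
\bibitem[And18]{And} Y. Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. IH\'ES 127 (2018).
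\bibitem[BB17]{BB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem[BDL17]{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).
\bibitem[BE21]{BE} S. Boucksom, D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).
\bibitem[Ber90]{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, AMS, 1990.
\bibitem[BGM22]{BGM} S. Boucksom, W. Gubler, F. Martin, \emph{Differentiability of relative volumes over an arbitrary non-Archimedean field}, IMRN (2022).
\bibitem[Bha18]{Bha18} B. Bhatt, \emph{On the direct summand conjecture and its derived variant}, Invent. Math. 212 (2018).
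\bibitem[Bha20]{Bha20} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.
\bibitem[BJ18]{BJ18} S. Boucksom, M. Jonsson, \emph{Singular semipositive metrics on line bundles on varieties over trivially valued fields}, arXiv:1801.08229v1.
\bibitem[BJ21]{BJ21} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, I}, arXiv:2107.11221.
\bibitem[BJ22]{BJ22} S. Boucksom, M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse 31 (2022).
\bibitem[BJ23]{BJ23} S. Boucksom, M. Jonsson, \emph{Measures of finite energy in pluripotential theory: a synthetic approach}, arXiv:2307.01697.
\bibitem[BJ26]{BJ26} S. Boucksom, M. Jonsson, \emph{From complex to non-Archimedean geometry: an approach to the YTD conjecture}, arXiv:2602.10800.
\bibitem[BLXZ23]{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, \emph{The existence of the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi 11 (2023).
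\bibitem[BMP+23]{BMP} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES 138 (2023).
\bibitem[BP08]{BP} B. Berndtsson, M. P\u aun, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).
\bibitem[CM15]{CM} H. Chen, C. Maclean, \emph{Distribution of logarithmic spectra of the equilibrium energy}, Manuscripta Math. 146 (2015).
\bibitem[Dar15]{Dar} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).
\bibitem[DDL18]{DDL} T. Darvas, E. Di Nezza, C. H. Lu, \emph{$L^1$ metric geometry of big cohomology classes}, arXiv:1802.00087.
\bibitem[dJ96]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[DXZ23]{DXZ} T. Darvas, M. Xia, K. Zhang, \emph{A transcendental approach to non-Archimedean metrics of pseudoeffective classes}, arXiv:2302.02541.
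\bibitem[DZ25]{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint, 2025.
\bibitem[FHX26]{FHX} Y. Fang, J. Han, M. Xia, \emph{The envelope property for unibranch projective varieties}, arXiv:2611.26301.
\bibitem[GR03]{GR} O. Gabber, L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, 2003.
\bibitem[Ill71]{Ill} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, 1971.
\bibitem[KK12]{KK} K. Kaveh, A. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).
\bibitem[Mus02]{Mus} M. Musta\c t\u a, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[Reb20]{Reb} R. Reboulet, \emph{Plurisubharmonic geodesics in spaces of non-Archimedean metrics of finite energy}, arXiv:2012.07972.
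\bibitem[Reb21]{Reb21} R. Reboulet, \emph{The space of finite-energy metrics over a degeneration of complex manifolds}, arXiv:2107.04841.
\bibitem[Reb25]{Reb25} R. Reboulet, \emph{Filtrations and asymptotic geometry of non-Archimedean norms on section rings}, arXiv:2508.16322.
\bibitem[RW26]{RW} R. Reboulet, Y. Wu, \emph{Quasimonomial Monge--Amp\`ere equations for big classes}, arXiv:2611.24589.
\bibitem[Tem16]{Tem} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, arXiv:1410.3079.
\bibitem[WN14]{WN} D. Witt Nystr\"om, \emph{Transforming metrics on a line bundle to the Okounkov body}, Ann. Sci. \'ENS 47 (2014).
\bibitem[Wu26]{Wu} L. Wu, \emph{On the local theory of non-archimedean psh functions}, arXiv:2609.27610.
\bibitem[XZ21]{XZ} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\end{thebibliography}

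\end{document}
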